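\documentclass[11pt]{amsart}
\usepackage{amssymb}
\parskip=\smallskipamount

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{problem}[theorem]{Problem}

\newcommand{\C}{\mathbb{C}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\id}{\mathrm{id}}
\newcommand{\Aut}{\mathrm{Aut}}
\newcommand{\ip}{\mathbin{\lrcorner}}
\newcommand\hra{\hookrightarrow}
\def\di{\partial}
\def\bs{\setminus}
\def\e{\epsilon}
\numberwithin{equation}{section}

\begin{document}
\title[A straightening theorem]{A straightening theorem \\ for polynomial embeddings}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Given a polynomial embedding $f\colon\C^k\hra\C^n$ with $n\ge k+2$, we find a
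holomorphic automorphism $\Phi$ of $\C^n$ such that $\Phi(f(x))=(x,0)$ for all
$x\in\C^k$. The best published bound was $n\ge 2k+1$.
\end{abstract}
\maketitle

\section{Introduction}
Let $f\colon\C^k\hra\C^n$, $0<k<n$, be a polynomial embedding, that is, an
algebraic isomorphism onto a closed subvariety. The embedding problem of affine
geometry asks whether an automorphism of $\C^n$ carries $f$ to the linear
embedding $\iota(x)=(x,0)$. A polynomial automorphism does so when $n=2$, by the
theorem of Abhyankar, Moh and Suzuki \cite{AM}, \cite{Su}, and when $n\ge 2k+2$,
by results of Jelonek, Kaliman, Nori and Srinivas \cite{Je}, \cite{Ka91},
\cite{Sr}. Counterexamples with $k=n-1\ge3$ are given in the recent preprint
\cite{OAI}; see \cite{WW} for further references.

We study the holomorphic form of the problem, and call $f$ {\em straightenable}
if $\Phi\circ f=\iota$ for a holomorphic automorphism $\Phi$ of $\C^n$. Kaliman
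proved that polynomial lines in $\C^3$ are straightenable \cite{Ka92}. Later
Kaliman \cite{Ka15} and Feller and Stampfli \cite{FS} showed that two algebraic
embeddings of a smooth affine $k$-fold in $\C^n$ are holomorphically equivalent
if $n\ge 2k+1$. In that range a generic projection to a hyperplane has only
finitely many double points. We settle the problem in every codimension
greater than one.

\begin{theorem}
\label{Main}
Every polynomial embedding $f\colon\C^k\hra\C^n$ with $n\ge k+2$ is
straightenable.
\end{theorem}

The first case outside the range $n\ge2k+1$ is that of planes in $\C^4$. The word
`polynomial' cannot be omitted, since non-straightenable proper holomorphic
embeddings $\C^k\hra\C^n$ exist whenever $0<k<n$ \cite{FGR}, \cite{F99}.

We deduce theorem \ref{Main} in \S\ref{S4} from one known result and one new one.
Call an injective holomorphic map on a neighborhood of a compact set
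$C\subset\C^n$ a {\em Runge map} if it is a uniform limit of automorphisms near
$C$. Let $\Aut(\C^n,X)$ be the group of holomorphic automorphisms fixing $X$
pointwise.

\begin{theorem}
\label{KK}
{\rm (Kaliman-Kutzschebauch)}
Let $X\subset\C^n$ be a closed algebraic submanifold of codimension at least two,
and let $C\subset \C^n$ be compact and polynomially convex. Let $h_t$, $t\in[0,1]$,
be a piecewise smooth isotopy of Runge maps near $C$ such that $h_0=\id$, $h_t$
fixes the points of $X$, and $h_t$ maps no other point to $X$. Then $h_1$ is a
uniform limit on $C$ of elements of $\Aut(\C^n,X)$.
\end{theorem}

Indeed, by Theorem 6 in \cite{KK} the complete algebraic vector fields vanishing
on $X$ generate the Lie algebra of all algebraic fields vanishing on $X$, so the
approximation scheme of \cite{FR} applies. The new result is an isotopy extension
theorem on arbitrarily large compact sets.

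\begin{theorem}
\label{Lift}
Let $n\ge k+2$. Let $j_t(x)\in\C^n$ be polynomial in $(x,t)\in\C^k\times\C$, and
assume that $(x,t)\mapsto(j_t(x),t)$ is a proper embedding over a convex
neighborhood of $[0,1]$. For every compact set $K\subset\C^n$ there is a smooth
family $V_t$, $t\in[0,1]$, of entire divergence free vector fields with
\begin{equation}
\label{lift}
	V_t\circ j_t=\di_t j_t
\end{equation}
whose flow exists on $K$ for all $t\in[0,1]$.
\end{theorem}

The idea comes from the interpolation theorem of Forstneri\v c, Ivarsson,
Kutzschebauch and Prezelj \cite{FIKP}. Their Lemma 2.2 composes two automorphisms.
The first matches finitely many points of a tame sequence with their targets, and
the second expels all unmatched points from a ball. We do the same with a
submanifold in place of the sequence. A large compact piece can be matched by
Anders\'en-Lempert theory, but the rest of the submanifold then returns to $K$.
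Under a finite linear projection this rest becomes a holomorphic family of finite
sets, with collisions, and in \S\ref{S2} we expel such families by an Oka
principle. The stratified fibrewise approach goes back to Eliashberg and Gromov
\cite{EG}; families of distinct points, without an obstacle, were moved by
automorphisms in \cite{KR}. A single projection would meet topological
obstructions in low codimension. We avoid them by enlarging $K$ in small steps
and choosing a new projection each time. All steps preserve volume, which allows
us to return to polynomial maps after each of them.

The following is immediate from theorem \ref{Main}.

\begin{corollary}
Let $X\subset\C^n$ be a closed algebraic subvariety isomorphic to $\C^k$. If
$n\ge k+2$, then $\C^n\bs X$ is biholomorphic to $\C^k\times(\C^{n-k}\bs\{0\})$,
and every holomorphic automorphism of $X$ extends to one of $\C^n$. Every
polynomial embedding $\C^{n-1}\hra\C^n$ becomes straightenable in
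$\C^{n}\times\C$.
\end{corollary}

Our method needs two normal directions, and we leave hypersurfaces open.

\begin{problem}
Is every polynomial embedding $\C^{n-1}\hra\C^n$, $n\ge3$, straightenable?
\end{problem}

The following standard facts will be used without comment; see \cite{F17}.
Runge maps preserve polynomial convexity, and a holomorphic map close to the
identity on a ball is a Runge map on a smaller ball. If $C$ is polynomially
convex and $C'$ is a compact holomorphically convex subset of a closed subvariety
$Y$ with $C\cap Y\subset C'$, then $C\cup C'$ is polynomially convex
(Lemma 6.5 in \cite{F99}). Pseudoconvex Runge domains and polynomially convex
compact sets in $\C^d$ have no complex cohomology in degrees $\ge d$.

\section{Expelling a family of finite sets}
\label{S2}
In this section $m\ge2$, $S$ is a convex domain in a complex Euclidean space or a
point, and $(y,w)$ are coordinates on $S\times\C^m$. Forms, vector fields, the
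operator $d$ and Jacobians refer to $w$ only. Put
$\lambda=w_1\,dw_2\wedge\dots\wedge dw_m$ and $\omega=d\lambda$. An $(m-2)$-form
$\gamma$ is a {\em potential} of the field $V$ if $V\ip\omega=d\gamma$.

A {\em polynomial isotopy} is a family of automorphisms
$\Theta_\sigma(y,w)=(y,\theta_\sigma(y,w))$ with Jacobian one such that
$\Theta_0=\id$ and both $\Theta_\sigma$ and $\Theta_\sigma^{-1}$ are polynomial
in $(\sigma,y,w)$. We need three known results. The first follows by writing
polynomial divergence free fields as sums of shear fields and composing their
flows.

\begin{theorem}
\label{AL}
{\rm (Anders\'en \cite{An}, Forstneri\v c and Rosay \cite{FR}.)}
Let $V_\sigma$ be holomorphic divergence free fields on $S\times\C^m$, continuous
in $\sigma\in[0,1]$. If their flow exists on a compact set $C$ for
$\sigma\in[0,1]$, then it is a uniform limit on $[0,1]\times C$ of polynomial
isotopies.
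\end{theorem}

Let $h\colon W\to S$ be a holomorphic submersion. A {\em dominating spray} over a
holomorphic map $g\colon T\to W$ is a holomorphic map $s\colon T\times\C^N\to W$
such that $s(x,0)=g(x)$ and $s(x,\cdot)$ maps into the fibre through $g(x)$,
submersively at $0$. The submersion is {\em convexly elliptic} if the base is
covered by open sets $U$ such that every holomorphic map from a neighborhood of a
compact convex set to $h^{-1}(U)$ admits such a spray near that set.

\begin{theorem}
\label{Kus}
{\rm (Kusakabe \cite{Ku24}, Theorem 4.2.)}
Let $T$ be a Stein manifold and let $C\subset T\times\C^m$ be proper over $T$ and,
locally over $T$, holomorphically convex. Then $(T\times\C^m)\bs C\to T$ has the
Oka property. In particular, every holomorphic section admits a dominating spray.
\end{theorem}

\begin{theorem}
\label{Oka}
{\rm (Forstneri\v c, Kusakabe.)}
Let $W\to S$ be a holomorphic submersion onto a Stein manifold. Assume that $S$
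has a finite stratification by closed subvarieties, with smooth strata, such that
$W$ is convexly elliptic over each stratum. Then every continuous section which
is holomorphic near a closed subvariety $S'$ is homotopic, relative to $S'$, to a
holomorphic section.
\end{theorem}

Here convex ellipticity gives the parametric Oka property over the strata
(Theorem 1.3 in \cite{Ku21}), and hence the local homotopy approximation property.
The latter implies the stratified Oka principle; see Theorems 6.2.2 and 6.6.6 in
\cite{F17}, and \cite{F10}.

For $A\subset S\times\C^m$ and $L\subset S$ write $A_L=A\cap(L\times\C^m)$. Call
$A$ {\em admissible} if $A_L$ is compact and polynomially convex for every compact
convex $L\subset S$.

\begin{proposition}
\label{expel}
Let $Z\subset S\times\C^m$ be a closed complex submanifold of pure dimension
$\dim S$ which projects properly to $S$. Let $A\subset A'$ be admissible sets with
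$A\cap Z=\emptyset$. Assume that there are a vector $v\in\C^m\bs\{0\}$, an open set
$U$, and a compact set $Q\subset U$ containing $A'\bs A$, such that
\begin{itemize}
\item[(P)] if the segment from $z$ to $z+s(0,v)$, $s>0$, lies in $U$ and ends in
$A$ (resp.\ $A'$), then $z\in A$ (resp.\ $z\in A'$).
\end{itemize}
Then for every compact convex $L\subset S$ there is a neighborhood $N$ of $A_L$
with the following property. Given $\e>0$, some polynomial isotopy satisfies
$|\Theta_\sigma-\id|<\e$ on $N$ for $\sigma\in[0,1]$, and
$\Theta_1(Z_L)\cap A'=\emptyset$.
\end{proposition}

\begin{proof}
{\em Step 1: the space of positions of $Z$.}
Let $\cI$ be the ideal sheaf of $Z$ and $I_y$ the ideal it induces on the fibre
over $y$. As $Z$ is smooth and finite over $S$, it is flat over $S$. Hence the
direct images of $\cO/\cI$ and $\cO/\cI^2$ are vector bundles with fibres
$\cO/I_y$ and $\cO/I_y^2$.

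Consider pairs $(u,\beta)$ of germs along the finite set $Z_y$, where $u$ is an
injective, locally biholomorphic map to $\C^m$, $\beta=\sum_J\beta_J\,du_J$ is an
$(m-2)$-form, and
\begin{equation}
\label{W}
	u^*\lambda-\lambda-d\beta\equiv0 \pmod{I_y}.
\end{equation}
These conditions depend only on the classes of the $u_i$ and $\beta_J$ modulo
$I_y^2$, and we identify pairs with the same classes. Let $W$ be the set of all
$(y,u,\beta)$. It lies in the vector bundle $\mathcal B\to S$ of all tuples of
classes $(u_i,\beta_J)$.

Any variation of $(u,\beta)$ can be written as
\begin{equation}
\label{var}
	\delta u=V\circ u,\qquad \delta\beta=u^*(V\ip\lambda+\gamma),
\end{equation}
with germs $V,\gamma$ along $u(Z_y)$. By Cartan's formula the left side of
(\ref{W}) then varies by $u^*(V\ip\omega-d\gamma)$, which can be any
$(m-1)$-form. So $W$ is a manifold, $W\to S$ is a submersion, and (\ref{var}) is
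tangent to the fibre precisely when
\begin{equation}
\label{tan}
	V\ip\omega\equiv d\gamma \pmod{u_*I_y}.
\end{equation}
If $c$ is a locally constant vector near $Z_y$, the {\em translation}
\begin{equation}
\label{transl}
	(u,\beta)\mapsto(u+c,\ \beta+c_1u_2\,du_3\wedge\dots\wedge du_m)
\end{equation}
preserves (\ref{W}). Let $W_A\subset W$ be the open set where $\{y\}\times u(Z_y)$
misses $A$, and define $W_{A'}$ likewise. Then $s_0=(\id,0)$ is a holomorphic
section of $W_A$.

{\em Step 2: sprays.}
Stratify $S$ so that the number of points in $Z_y$ is locally constant on each
stratum. Locally on a stratum these points are holomorphic functions
$a_1(y),\dots,a_d(y)$. By (\ref{transl}), $W_A$ is there the fibre product of
$$
	\mathcal C=\{(y,c_1,\dots,c_d)\colon c_i\in \C^m
	\text{ distinct},\ (y,c_i)\notin A\}
$$
and of the spaces $\mathcal J_i$ of solutions of (\ref{W}) at the single point
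$a_i(y)$ with $u(a_i(y))=0$. We find a spray in each factor over a holomorphic map
defined for $x$ near a compact convex set.

For $\mathcal C$ we choose $\tilde c_i(x,\zeta_1,\dots,\zeta_i)$ successively.
The pullback of $A$, together with the graphs of
$\tilde c_1,\dots,\tilde c_{i-1},c_{i+1},\dots,c_d$, satisfies the hypothesis of
theorem \ref{Kus} over the space of $(x,\zeta_1,\dots,\zeta_{i-1})$. The section
$c_i(x)$ avoids this set. Let $\tilde c_i$ be a dominating spray over it in the
complement. Then $(\tilde c_1,\dots,\tilde c_d)$ is a dominating spray in
$\mathcal C$.

For $\mathcal J_i$ choose polynomial representatives, holomorphic in $x$, of the
given map and of a frame of the vertical tangent bundle along it. By (\ref{var})
we get germs $V,\gamma$ at $0$, linear in $\zeta\in\C^N$, which satisfy $V(0)=0$
and (\ref{tan}). Write $V=V'+V''$, where $V'$ has potential $\gamma$ and $V''$ has
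coefficients in $u_*I_y$. Both fields vanish at $0$. Their time one maps $T',T''$
are therefore defined as germs at $0$ for every $\zeta$, with jets entire in
$\zeta$. The flow of $V''$ preserves $u_*I_y$, so Cartan's formula gives
$(T'\circ T'')^*\lambda\equiv\lambda+d\mu$ modulo $u_*I_y$, where
$$
	\mu=\int_0^1(\exp sV'')^*(V''\ip\lambda)\,ds
	+(T'')^*\!\int_0^1(\exp sV')^*(V'\ip\lambda+\gamma)\,ds .
$$
Thus $(T'\circ T''\circ u,\ \beta+u^*\mu)$ lies in $\mathcal J_i$. Its derivative
at $\zeta=0$ is (\ref{var}), so it is a dominating spray. The same argument works
for $A'$. Hence $W_A$ and $W_{A'}$ are convexly elliptic over each stratum.

{\em Step 3: a continuous solution.}
Fix an open set $U'$ with $Q\subset U'\Subset U$. For each point of $\mathcal B$
choose a locally constant function $\chi$, with values $0$ and $1$, on a
neighborhood of the finite set $\{y\}\times u(Z_y)$, such that $\chi=1$ on $Q$ and
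$\chi=0$ outside $U'$. For all nearby points of $\mathcal B$, the function
$\chi(y,u(\cdot))$ is locally constant near $Z_y$, and its class modulo $I_y^2$
depends holomorphically on the point. A partition of unity on $\mathcal B$
combines these into a locally constant function $\kappa$ near $Z_y$, with values
in $[0,1]$, depending smoothly on the point of $\mathcal B$.

Consider the vertical field on $\mathcal B$ given by infinitesimal translation,
$$
	\dot u=\kappa v,\qquad \dot\beta_{(3,\dots,m)}=\kappa v_1u_2 ,
$$
the other coefficients being constant. It grows at most linearly on each fibre,
so it is complete. Its flow preserves $du$ and (\ref{W}). If $u(a)=u(a')$ at some
time, with $a,a'\in Z_y$, then $\kappa(a)=\kappa(a')$ at all nearby times. The set
of such times is thus open and closed, so distinct points never collide, and the
flow preserves $W$.

Each point $(y,u(a))$ is at rest or moves in the direction $v$ along a segment in
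$U$. By (P) it can enter neither $A$ nor $A'$. So the flow deforms $s_0$ through
continuous sections of $W_A$. A point which is in $A'$ at time $T$ has been in
$A'\bs A\subset Q$ all along, moving with velocity $v$. This is impossible when
$T|v|>\mathrm{diam}\,Q$. Hence $s_0$ is homotopic in $W_A$ to a section of $W_{A'}$.

{\em Step 4: the automorphisms.}
By theorem \ref{Oka} we may take this section, $s_1$, to be holomorphic. Apply the
theorem again to the pullback of $W_A$ to $\C\times S$, with interpolation on
$\{0,1\}\times S$. We get a holomorphic family of sections
$s_\sigma=(u_\sigma,\beta_\sigma)$ of $W_A$, $\sigma\in\C$, joining $s_0$ to $s_1$.
By Cartan's theorem B we can represent $u$ and the $\beta_J$ by holomorphic
functions on $\C\times S\times\C^m$.

The map $(\sigma,y,w)\mapsto(\sigma,y,u_\sigma(y,w))$ is biholomorphic near
$\C\times Z$. It takes this set onto a closed submanifold $\tilde Z$ disjoint from
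$\C\times A$; let $\tilde\cI$ be its ideal sheaf. Define $V,\gamma$ near $\tilde Z$
by (\ref{var}) with $\delta=\di_\sigma$. By (\ref{tan}), $\gamma$ is a potential of
a field which equals $V$ on $\tilde Z$. This property depends only on $\gamma$
modulo $\tilde\cI^2$, so by theorem B we may assume that $\gamma$ is globally
defined.

Let $C$ be a compact polynomially convex neighborhood of $[0,1]\times A_L$ disjoint
from $\tilde Z$. Near $C$ the form $\gamma$ has coefficients in $\tilde\cI^2$, so
it can be approximated there by global forms with coefficients in $\tilde\cI^2$.
Subtracting one of them makes $\gamma$ as small as we wish on $C$. The flow of the
field with potential $\gamma$ then equals $u_\sigma$ on $Z$, and is close to the
identity on a fixed neighborhood of $A_L$. Theorem \ref{AL} completes the proof.
\end{proof}

\section{Proof of theorem \ref{Lift}}
\label{S3}
Put $m=n-k$, $f=j_0$, $X_t=j_t(\C^k)$ and $X=X_0$. From now on $\omega$ is the
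standard volume form of $\C^n$, and $t\in[0,1]$ unless stated otherwise.

By theorem B there are entire maps $r_t\colon\C^n\to\C^k$ with $r_t\circ j_t=\id$.
There are also entire $(n-2)$-forms $\gamma_{1,t},\dots,\gamma_{n,t}$ whose
coefficients vanish on $X_t$ and which satisfy
$d\gamma_{i,t}=\di_{z_i}\ip\omega$ at the points of $X_t$. Indeed, on forms with
coefficients vanishing on $X_t$ the map $\gamma\mapsto d\gamma|_{X_t}$ is
$\cO$-linear, and it is locally onto because $k\le n-2$. All these objects can be
taken holomorphic in $t$ near $[0,1]$. For an entire map $v\colon\C^k\to\C^n$ let
$\cE_t(v)$ be the field with potential $\sum_i(v_i\circ r_t)\gamma_{i,t}$. Then
$\cE_t(v)\circ j_t=v$.

A {\em lift} is a smooth family of entire divergence free fields satisfying
(\ref{lift}), for example $\cE_t(\di_tj_t)$. The flow $\psi_t$ of a lift exists
for all $t\in[0,1]$ on an open set $\mathcal D\supset X$, and
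\begin{equation}
\label{flow}
	\psi_t\circ f=j_t,\qquad \psi_t(\mathcal D\bs X)\cap X_t=\emptyset .
\end{equation}
Call a compact set {\em liftable} if it lies in $\mathcal D$ for some lift. We
must show that large balls are liftable. In the next lemma $\Psi_t$ denotes a
smooth path of automorphisms of $\C^n$ with Jacobian one and $\Psi_0=\id$.

\begin{lemma}
\label{crit}
A compact polynomially convex set $K$ is liftable in each of the following cases.
\begin{itemize}
\item[(a)] There is a ball $B_0$ such that, for every compact $M\subset\C^k$ and
$\e>0$, some path satisfies $\Psi_t(K)\subset B_0$ and $|\Psi_t\circ f-j_t|<\e$
on $M$.
\item[(b)] There is a bounded neighborhood $N$ of $K$ such that, for every compact
$M\subset\C^k$ and $\e>0$, there are a compact set $M'\supset M$ and a path for
which $g_t=\Psi_t^{-1}\circ j_t$ satisfies $|g_t-f|<\e$ on $M'$ and
$g_t(\C^k\bs M')\cap N=\emptyset$.
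\end{itemize}
\end{lemma}

\begin{proof}
Fix a ball $B_1$. Let $g_t\colon\C^k\to\C^n$ be a smooth family of entire maps with
$g_0=f$, close to $j_t$ on a sufficiently large compact set. We claim that there
is a smooth family of injective holomorphic maps $\chi_t$ on $B_1$, close to the
identity and with Jacobian one, such that $\chi_0=\id$ and
$\chi_t\circ j_t=g_t$ on $j_t^{-1}(B_1)$.

The entire map $\chi_t'=\id+(g_t-j_t)\circ r_t$ is close to the identity on a ball
as large as we like, and $\chi'_t\circ j_t=g_t$. Let $J_t$ be its Jacobian and put
$$
	\xi_t=\Big(\int_0^{z_1}(1-J_t)\,dz_1\Big)\di_{z_1},\qquad
	\xi_t'=\xi_t-\cE_t(\xi_t\circ j_t).
$$
The field $\xi_t'$ is small near $\overline B_1$, vanishes on $X_t$, and has
divergence $1-J_t$. By Moser's argument the time one map $\mu_t$ of
$\xi_t'/(1+s(J_t-1))$, $0\le s\le1$, satisfies $\mu_t^*(J_t\omega)=\omega$. So
$\chi_t=\chi_t'\circ\mu_t$ proves the claim. The claim also holds for the constant
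family $f$ in place of $j_t$.

In case (a) take $B_1\Supset B_0$ and $g_t=\Psi_t\circ f$, and put
$\phi_t=\chi_t^{-1}\circ\Psi_t$. In case (b) take $B_1\Supset N$, apply the claim
for the constant family to $g_t=\Psi_t^{-1}\circ j_t$, and put
$\phi_t=\Psi_t\circ\chi_t$. In both cases $\phi_t\circ f=j_t$ near $f^{-1}(K)$.
Moreover, if $z$ is near $K$ and $\phi_t(z)=j_t(x)$, then $z=f(x)$. In case (a)
this holds because $\Psi_t(z)=\chi_t(j_t(x))=\Psi_t(f(x))$. In case (b) we have
$g_t(x)=\chi_t(z)\in N$, so $x\in M'$ and $f(x)\in B_1$, whence
$\chi_t(f(x))=\chi_t(z)$.

Let $K'$ be a small polynomially convex compact neighborhood of $K$, and let $Y_t$
be the infinitesimal generator of $\phi_t$. The set $\phi_t(K')$ is polynomially
convex. Near it, $Y_t$ satisfies (\ref{lift}) at all points of $X_t$. It is also a
limit of entire divergence free fields there, since this is true of the generator
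of $\chi_t^{\pm1}$ on a ball.

Fix $t=t_0$ and let $V$ be such an approximating field. The map
$v=\di_tj_t-V\circ j_t$, viewed on $X_t$, is small in a fixed neighborhood of
$\phi_t(K')$. By the Oka-Weil theorem with interpolation its components have entire
extensions $\tilde v_i$ which are small near $\phi_t(K')$. After adding to $V$ the
field with potential $\sum\tilde v_i\gamma_{i,t}$, we may assume that $V$ satisfies
(\ref{lift}) at $t_0$. Then $V+\cE_t(\di_tj_t-V\circ j_t)$ is a lift which is close
to $Y_t$ on $\phi_t(K')$ for $t$ near $t_0$. A partition of unity in $t$ gives a
lift which is as close as we wish to $Y_t$ on $\phi_t(K')$ for all $t$. Its flow
exists on $K$ by Gronwall's inequality.
\end{proof}

We exhaust a ball $B=\{\varphi<r^2\}$, $\varphi(z)=|z-z_0|^2$, by sublevel sets of
a function with a pole along $X$.

\begin{lemma}
\label{Morse}
There are arbitrarily large balls $B$, with $bB$ transverse to $X$, and continuous
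plurisubharmonic functions $\rho\colon\C^n\to[-\infty,\infty)$ with
$X=\{\rho=-\infty\}$, smooth and strongly plurisubharmonic off $X$, such that
\begin{itemize}
\item[(i)] the critical points of $\rho$ in $B\bs X$ are finite in number,
nondegenerate, and of index at most $k+1\le n-1$;
\item[(ii)] at no point of $bB\bs X$ is $d\rho$ a nonpositive multiple of
$d\varphi$.
\end{itemize}
\end{lemma}

\begin{proof}
Choose $z_0\notin X$ so that $\varphi|_X$ is a Morse function, and let $r^2$ be a
large regular value of it. Let $F$ be a tuple of polynomials generating the ideal
of $X$, and put $\rho_N=\log|F|^2+N\varphi$. Consider critical points of $\rho_N$
in $\overline B\bs X$ converging to a point $q$ as $N\to\infty$. If $q\notin X$,
then $q=z_0$, and the points are eventually nondegenerate minima.

Suppose that $q\in X$. In local coordinates with $X=\{w=0\}$ we have $F=G(x,w)w$,
where the matrix $G$ is injective. The $x$-gradient of $\log|F|^2$ is bounded, and
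its $w$-gradient is comparable to $1/|w|$. Hence $q$ is a critical point of
$\varphi|_X$, and so $q\in B$. As $d\varphi(q)\ne0$, it also follows that $|w|$ is
comparable to $1/N$. In the coordinates $x$ and $\zeta=Nw$,
$$
	\rho_N+2\log N=N\varphi(x,0)+\log|G(x,0)\zeta|^2+\ell_x(\zeta)+O(1/N)
$$
in the $\mathcal C^2$ sense, with $\ell_x$ real linear. The Hessian of
$\log|G\zeta|^2$ in $\zeta$ is nondegenerate of index one. So for large $N$ the
critical point is nondegenerate, and its index is one more than that of
$\varphi|_X$ at $q$, which is at most $k$.

Thus for all $N\ge N_0$ the critical points in $\overline B\bs X$ lie in a compact
subset of $B\bs X$ and satisfy (i). Take $\rho=\rho_{N_0}$. A failure of (ii) would
give a critical point of some $\rho_N$, $N\ge N_0$, on $bB$.
\end{proof}

The next lemma contains the two steps of matching and expelling.

\begin{lemma}
\label{noncrit}
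Let $\rho$ be as above, with no critical values on $\overline B\bs X$ in $[a,b]$.
If $\{\rho\le a\}\cap\overline B$ is liftable, then so is
$\{\rho\le b\}\cap\overline B$. The same holds for a function with these
properties which is defined only on a pseudoconvex Runge open set, provided that
$\{\rho\le b+\eta\}\cap\{\varphi\le r^2+\eta\}$ is compact for small $\eta>0$.
\end{lemma}

\begin{proof}
Cover $\{a\le\rho\le b\}\cap\overline B$ by finitely many small balls $U_i$ with
closures disjoint from $X$. By (ii) we can do this so that a constant vector $v_i$
satisfies $v_i\rho>0$ on $\overline U_i$, and also $v_i\varphi>0$ there if
$\overline U_i$ meets $bB$. Let $\chi_i$ be a subordinate partition of unity on
this set. Subtracting $\delta\chi_1,\delta\chi_2,\dots$ in succession from
$\rho-s$ leads from the level $s$ to the level $s+\delta$. For small $\delta$,
independent of $s$, all intermediate functions are plurisubharmonic and have
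positive derivative along $v_i$ on $\overline U_i$.

It therefore suffices to treat two consecutive functions $\rho_0\ge\rho_1$, which
agree outside a compact subset of one ball $U=U_i$. For small $\eta\ge0$ the sets
$$
	K_\nu^\eta=\{\rho_\nu\le\eta\}\cap\{\varphi\le r^2+\eta\}\qquad(\nu=0,1)
$$
are polynomially convex, and $K_\nu^\eta$ is a neighborhood of $K_\nu^{\eta'}$ for
$\eta'<\eta$. The pair $K_0^\eta\subset K_1^\eta$ satisfies (P) on $U$ for every
direction close to $v_i$. Assume that $K_0^0$ is liftable, with flow $\psi_t$, and
fix $\eta>0$ with $K_0^{2\eta}\subset\mathcal D$. We verify condition (b) of lemma
\ref{crit} for $K=K_1^0$ and $N=K_1^{\eta/2}$.

{\em Matching.}
Choose a linear surjection $p_0\colon\C^n\to\C^k$ which is proper on $X$ and whose
kernel contains a vector close to $v_i$. For large $R$ we have $|p_0|<R-1$ on
$K_1^{2\eta}\cup\overline U$. The compact sets $M_l=\{|p_0\circ f|\le R+l\}$
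contain any given compact set when $R$ is large. By theorem \ref{AL} there is a
polynomial isotopy $\Psi_t$ as close as we wish to $\psi_t$ near
$K_0^{2\eta}\cup f(M_3)$. The embeddings $g_t=\Psi_t^{-1}\circ j_t$ are polynomial
in $(x,t)$ and close to $f$ on $M_3$. By (\ref{flow}) and the properness of $j$,
\begin{equation}
\label{outer}
	g_t(\C^k\bs M_3)\cap K_0^{2\eta}=\emptyset .
\end{equation}

{\em The projection.}
A linear map $p\colon\C^n\to\C^k$ is proper on $g_t(\C^k)$ if its kernel contains
no point at infinity of this variety. For each $t$ this fails only on a proper
algebraic set of maps $p$. The union of these sets over real $t\in[0,1]$ is
semialgebraic of positive codimension. Further, the closure of
$\{(g_t(x),t)\}$ in $\mathbb P^n\times\C$ has a $k$-dimensional part at infinity,
which a generic kernel meets over only finitely many $t$.

We can thus choose $p$ close to $p_0$ so that each $p\circ g_t$, $t\in[0,1]$, is
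proper, and so that $(x,t)\mapsto(p(g_t(x)),t)$ is proper over
$\C^k\times(\Omega\bs\Sigma)$. Here $\Omega\subset\C$ is a neighborhood of $[0,1]$
and $\Sigma$ is a finite set, which we take to lie in $[0,1]$ and to contain $0$
and $1$. Use linear coordinates $(y,w)$ with $y=p(z)$, and put
$$
	D=\{|y|<R+2\},\qquad L=\{|y|\le R+1\}.
$$
Since $|p\circ g_t|>R+2$ on $bM_3$, the part of $g_t(\C^k)$ over $D$ is a disjoint
union of two closed submanifolds, finite over $D$: the matched part
$P_t\subset g_t(M_3)$ and the rest $Z_t$. The first is close to $X$ and misses
$\overline U$. The second misses $K_0^{2\eta}$ by (\ref{outer}).

{\em Expelling at the exceptional times.}
For each $t_i\in\Sigma\bs\{0\}$ apply proposition \ref{expel} with $S=D$,
$Z=Z_{t_i}$, $A=K_0^{2\eta}\cup P_{t_i}$ and $A'=K_1^{2\eta}\cup P_{t_i}$. Let $N_i$
be the neighborhood and $\Theta^i_\sigma$ the isotopy obtained. Choose a smooth
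function $\sigma_i(t)\in[0,1]$ with $\sigma_i(t_i)=1$, supported so close to $t_i$
that $(P_t)_L\subset N_i$ on its support. The supports are to be disjoint and to
omit $0$. Let $\theta_t$ be the composition of the maps $\Theta^i_{\sigma_i(t)}$,
after each $\sigma_i$ has been approximated by a polynomial vanishing at $0$.

Then $\theta_t$ is a polynomial isotopy which preserves $y$ and is as close as we
wish to the identity on $K_0^{2\eta}\cup(P_t)_L$. Replace $g_t,P_t,Z_t$ by their
images under $\theta_t$; this does not change $p\circ g_t$. Now $Z_t$ misses
$K_0^\eta$ for all $t$. It also misses $K_1^\eta$ for $t\in\Sigma$ (for $t=0$
because $g_0=f$). By the properness of $(x,t)\mapsto(g_t(x),t)$, it then misses
$K_1^\eta$ for $t$ near $\Sigma$.

{\em Expelling at the other times.}
In each component of $[0,1]\bs\Sigma$ choose a closed interval $J$, and a union
$J_0\subset J$ of two short closed end intervals, such that $Z_t$ misses $K_1^\eta$
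for all $t$ in this component outside $J\bs J_0$. Let $S$ be the product of $D$
with a thin open rectangle around $J$. Let $Z$ and $P$ be the total spaces of the
families $Z_t$ and $P_t$ over $S$, and put
$$
	A=(K_0^\eta\times J)\cup(K_1^\eta\times J_0)\cup P,\qquad
	A'=(K_1^\eta\times J)\cup P .
$$
These sets are admissible, since a compact set fibred over a real interval with
polynomially convex fibres is polynomially convex. Proposition \ref{expel},
applied with the convex set $L\times J$, gives an isotopy $\Theta_{\sigma,t}$.

Let $\sigma(t)\in[0,1]$ be smooth, supported in $J$, and equal to $1$ on $J\bs J_0$.
Replace $g_t$ by $\Theta_{\sigma(t),t}\circ g_t$. For $t\in J\bs J_0$ the new $Z_t$
misses $K_1^\eta$. For $t\in J_0$ it misses $K_1^{\eta/2}$, because
$\Theta_{\sigma,t}$ is close to the identity on $K_1^\eta$.

The final family $g_t$ has the form $\Psi_t^{-1}\circ j_t$ for a new path $\Psi_t$.
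It is as close as we wish to $f$ on $M_0$, because $g_t(M_0)\subset(P_t)_L$.
Points of $M_3\bs M_0$ are mapped to $\{|y|>R-1/2\}$, which misses $N$, and no
point outside $M_3$ is mapped to $N$. This is condition (b) with $M'=M_0$.
\end{proof}

To pass a critical level we move totally real discs. We quote the following from
Kutzschebauch and Wold, who build on L\o w and Wold \cite{LW}.

\begin{theorem}
\label{KW}
{\rm (\cite{KW}, Proposition 4.1, Corollary 4.4 and Lemma 6.4.)}
Let $K$ and $K\cup E$ be polynomially convex compact sets in $\C^n$, where $E$ is a
compact totally real manifold of dimension less than $n$. Let $e_t$ be an isotopy
of totally real embeddings of $E$, equal to the inclusion for $t=0$ and near
$K\cap E$, with $e_t(E\bs K)\cap K=\emptyset$. After an arbitrarily small
perturbation with the same properties, $K\cup e_t(E)$ is polynomially convex for
all $t$.

In that case $K$ has a neighborhood $N$ with the following property. For every
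neighborhood $U$ of $K$ there is a compact neighborhood $K^+\subset U$ of $K$ such
that, for every $\e>0$, some smooth family of entire maps $G_t$ with $G_0=\id$,
injective near $\overline N\cup E$, satisfies
$$
	|G_t-\id|+|\di_tG_t|<\e\ \text{ on } N,\qquad |G_t-e_t|<\e\ \text{ on } E,
$$
and the polynomial hull of $K^+\cup G_t(E)$ lies in $U\cup G_t(E)$.
\end{theorem}

Two comments on this formulation are in order. Proposition 4.1 of \cite{KW}
confines the hulls to a neighborhood of the compact set. We apply it to the
isotopy run forth and back, with a small neighborhood of $K$ in place of $K$. By
Corollary 4.4 and Rossi's local maximum principle, the hull of $K\cup e_t(E)$ can
then add only points so near $K$ that $e_t$ is the inclusion there. By the same
principle it adds none. Next, $G_t$ is obtained from finitely many entire maps by
a partition of unity in $t$. These maps can be taken arbitrarily close to the
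identity on $N$, which gives the bound on $\di_tG_t$.

We need a volume preserving version.

\begin{lemma}
\label{handle}
Let $E$ be a closed disc of dimension less than $n$ in a totally real affine
subspace. Let $K$ and $T=K\cup E$ be polynomially convex, with $K\cap E=bE$ and
$\check H^{n-1}(T;\C)=0$. Let $e_t\colon E\to\C^n$ be a continuous homotopy of the
inclusion, fixed near $bE$, with $e_t(E\bs bE)\cap K=\emptyset$. Then some
polynomial isotopy of $\C^n$ is as close as desired to the identity on $K$ and to
$e_t$ on $E$, uniformly in $t$.
\end{lemma}

\begin{proof}
By Gromov's parametric, relative and $\mathcal C^0$-dense h-principle for totally
real immersions (\S2.4.5 in \cite{Gr}), we may assume that $e_t$ is a smooth family
of totally real immersions. Since $2\dim E+1<2n$, general position makes them
embeddings. Apply theorem \ref{KW}; we may take $N$ pseudoconvex and Runge. Choose
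affine coordinates with $E\subset\Lambda=\{z_n=0\}$.

We claim that $T$ has a neighborhood $N'$, and $K$ a neighborhood $N_0\subset N'$,
such that every entire $n$-form $\alpha$ which is small on $N$ has a primitive on
$N'$ which vanishes at the points of $E$ and is small on $N_0$.

Let $\Omega^q_i$ be the sheaf of $q$-forms with coefficients divisible by $z_n^i$.
Integration in $z_n$ gives a global primitive $\Pi\alpha\in\Omega_1^{n-1}$. The map
$d\colon\Omega_1^{n-1}(N)\to\Omega^n(N)$ is onto. Indeed, a primitive exists as
$H^n(N)=0$. Its pullback to $\Lambda$ can be removed by an exact form, as
$H^{n-1}(N\cap\Lambda)=0$. What remains along $\Lambda$ has the form
$dz_n\wedge\beta'$, and is removed by $d(z_n\beta')$. By the open mapping theorem
$\alpha$ therefore has a small primitive $\alpha_1\in\Omega^{n-1}_1(N)$.

On a thin tube $O\Subset N$ around $K\cap\Lambda$, integration in $z_n$ gives
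$\alpha_1-\Pi\alpha=d\beta$ with $\beta\in\Omega_2^{n-2}(O)$ small. Choose open
sets $N_1\supset K$ and $N_2\supset E$, with $N_1\subset N$ and
$N_1\cap N_2\subset O$, whose union $N'$ is Stein. By theorem B and the open
mapping theorem, $\beta=\beta_1-\beta_2$ with small
$\beta_i\in\Omega_2^{n-2}(N_i)$. The forms $\alpha_1-d\beta_1$ and
$\Pi\alpha-d\beta_2$ agree on $N_1\cap N_2$. This proves the claim for any
$N_0\Subset N_1$.

Since $\check H^{n-1}(T;\C)=0$, there is a Stein neighborhood $N''\subset N'$ of
$T$ on which every closed holomorphic $(n-1)$-form on $N'$ is exact. Take
$U\Subset N_0\cap N''$ in theorem \ref{KW}, and then take $\e$ small. The form
$$
	\xi_t=\sum_i(-1)^{i-1}\,\di_tG_{t,i}\;
	dG_{t,1}\wedge\dots\wedge\widehat{dG_{t,i}}\wedge\dots\wedge dG_{t,n}
$$
is entire and small on $N$. Subtracting the primitive of $d\xi_t$ given by the
claim, we get a closed form $\eta_t$ on $N'$ which equals $\xi_t$ at the points of
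$E$ and is small on $N_0$. It can be chosen continuously in $t$: for $t$ near $t_0$
use $\eta_{t_0}+(1-\Pi d)(\xi_t-\xi_{t_0})$, and patch by a partition of unity.

Define $Y_t$ near $\overline U\cup G_t(E)$ by $G_t^*(Y_t\ip\omega)=\eta_t$. This
field has a potential, it is small on $U$, and $Y_t\circ G_t=\di_tG_t$ on $E$.
Its flow thus equals $G_t$ on $E$ and moves $K$ only slightly, inside $K^+$.
Approximate the potential by polynomial forms near the hull of $K^+\cup G_t(E)$,
patch in $t$, and apply theorem \ref{AL}.
\end{proof}

\begin{lemma}
\label{homotopy}
Let $E$ be a closed disc and let $b_t\colon bE\to\C^n\bs X_t$ be a continuous
family of maps. Any extension $a_0\colon E\to\C^n\bs X$ of $b_0$ belongs to a
continuous family of extensions $a_t\colon E\to\C^n\bs X_t$ of $b_t$.
\end{lemma}

\begin{proof}
Put $C_t=\C^n\bs X_t$. It is simply connected because $m\ge2$. By Alexander duality
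a small sphere $S^{2m-1}$ linking $X_t$ induces an isomorphism in homology, so its
inclusion in $C_t$ is a homotopy equivalence.

Fix $t_0$. As $X_{t_0}$ is algebraic, there is a ball $B_*$ containing the images
of all $b_t$, with boundary transverse to $X_{t_0}$, such that
$C_{t_0}\cap B_*\hra C_{t_0}$ is a homotopy equivalence. By properness and
transversality the sets $C_t\cap B_*$ form a trivial bundle over an interval around
$t_0$. Their inclusions in $C_t$ are homotopy equivalences, since both spaces
are homotopy equivalent to the linking sphere.

Subdivide $[0,1]$ into such intervals. At the start of each, deform the disc into
$B_*$ within $C_t$, keeping its boundary fixed, and then transport it in the
bundle. The total space is open, so each deformation at a fixed time can be spread
over a short interval.
\end{proof}

\smallskip
{\em Proof of theorem \ref{Lift}.}
Let $B$ and $\rho$ be given by lemma \ref{Morse}, and put
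$K(s)=\{\rho\le s\}\cap\overline B$. This set is liftable for $s\ll0$, since every
lift has $X\subset\mathcal D$, and it equals $\overline B$ for $s\gg0$. After a
small change of $\rho$, the critical values are distinct and $\rho$ is a quadratic
polynomial near each critical point. By lemma \ref{noncrit} it remains to pass a
critical value $c$. So assume that $K(s)$ is liftable for all $s<c$.

We use the standard model of a handle (Lemma 6.7 in \cite{F03}; see also \S3.11 in
\cite{F17}). For small $c_0>0$ it gives a number $c_1\in(0,c_0)$ and a function
$\tau\ge\rho-c$ on $\{\rho<c+3c_0\}$, strongly plurisubharmonic off $X$, with the
following properties. The difference $\tau-\rho$ is constant outside a small ball
around the critical point, $\tau$ has no critical values in $(0,3c_0)$ on
$\overline B$, and
$$
	E\subset\{\tau\le0\}\subset\{\rho\le c-c_1\}\cup E,\qquad
	\{\rho\le c+c_0\}\subset\{\tau\le2c_0\}.
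$$
Here $E$ is the flat totally real stable disc of the critical point, attached to
$K=K(c-c_1)$ along $bE$. Its dimension is at most $n-1$.

The sets $T=\{\tau\le0\}\cap\overline B$ and $K_0=T\cap K$ are polynomially convex,
and $T=K_0\cup E$. It suffices to show that $T$ is liftable. For then so is
$\{\tau\le a\}\cap\overline B$ for small $a>0$, and lemma \ref{noncrit}, applied to
$\tau$, shows that $K(c+c_0)$ is liftable.

Let $\psi_t$ be the flow of a lift with $K\subset\mathcal D$. We first find a
continuous family $a_t\colon E\to\C^n$ such that $a_0$ is the inclusion,
$a_t=\psi_t$ near $bE$, and
\begin{equation}
\label{disc}
	a_t(E\bs bE)\cap(\psi_t(K)\cup X_t)=\emptyset .
\end{equation}
Choose a slightly smaller disc $E'\subset E\bs bE$ such that the closed collar
between $bE'$ and $bE$ lies in $\mathcal D$. Put $a_t=\psi_t$ on the collar, and
extend it over $E'$ by lemma \ref{homotopy}.

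By (ii) there is a gradient-like field $\xi$ for $\rho$ near $K\bs X$ which points
out of $B$ along $bB$. The points of $K\bs X$ whose forward orbits remain in $K$
lie on stable manifolds of dimension at most $n-1$. Since
$\dim(E'\times[0,1])+n-1<2n$, a small perturbation of $a_t|_{E'}$, fixed on $bE'$
and for $t=0$, avoids their $\psi_t$-images. The compact set
$K\cap\bigcup_t\psi_t^{-1}(a_t(E'))$ is then carried out of $K$, for good, by the
flow of $\xi$, cut off to have compact support in $\mathcal D\bs(X\cup E')$.
Conjugating this flow by $\psi_t$ and applying it to $a_t|_{E'}$ gives (\ref{disc}).

Next, let $M\subset\C^k$ be any closed ball containing $f^{-1}(\overline B)$. We
check that
\begin{equation}
\label{flux}
	\check H^{n-1}(T\cup f(M);\C)=0 .
\end{equation}
By the Mayer-Vietoris sequence,
$H^{n-1}(\overline B\cup f(M))=H^{n-2}(X\cap\overline B)$. This group vanishes
since $f^{-1}(\overline B)$ is polynomially convex in $\C^k$ and $n-2\ge k$. By (i)
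and (ii), $\overline B$ is obtained from $K(c+c_0)$ by attaching cells of dimension
at most $n-1$, away from $X$. Hence $H^{n-1}(K(c+c_0)\cup f(M))=0$. For small
$a>0$ we have
$$
	\{\tau\le a\}\cap\overline B\subset K(c+c_0)\subset\{\tau\le2c_0\}\cap\overline B,
$$
and the first set is a retract of the last. So its union with $f(M)$ has vanishing
$H^{n-1}$ as well. Letting $a\to0$ gives (\ref{flux}).

By theorem \ref{AL} choose a polynomial isotopy $\Psi_t$ close to $\psi_t$ on a
fixed neighborhood of $K\cup f(M)$. On a fixed collar of $bE$ the map
$\Psi_t^{-1}\circ a_t$ is close to the inclusion. By a cutoff in this collar we
change it to a homotopy $e_t$ which is fixed near $bE$, with $\Psi_t\circ e_t$
close to $a_t$. By (\ref{disc}), $e_t(E\bs bE)$ misses $K_0\cup f(M)$.

Apply lemma \ref{handle} to the polynomially convex sets $K_0\cup f(M)$ and
$T\cup f(M)$, and let $\theta_t$ be the resulting isotopy. Then
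$\Psi_t\circ\theta_t$ is as close as we wish to $\psi_t$ on $K_0\cup f(M)$ and to
$a_t$ on $E$. So it maps $T$ into an open ball containing all the sets
$\psi_t(K)\cup a_t(E)$, and this ball does not depend on $M$. By case (a) of lemma
\ref{crit}, $T$ is liftable. \qed

\section{Proof of theorem \ref{Main}}
\label{S4}
Let $X=f(\C^k)$ and $m=n-k$. After an affine change of coordinates, $f(0)=0$ and
$df_0=\iota$. Let $L=L'\times L''\subset\C^k\times\C^m$ denote a product of closed
balls centered at the origin. A {\em cell} on $L$ is a Runge map $e$ near $L$ such
that $e(x,0)=f(x)$, and $e(x,w)\notin X$ for $w\ne0$. A cell for the embedding
$\iota$ is called {\em standard}. We first engulf compact sets in cells, in the
spirit of Stallings' topological unknotting theorem \cite{St}.

\begin{lemma}
\label{engulf}
Every closed ball $C\subset\C^n$ lies in the interior of $e(L)$ for some cell $e$.
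\end{lemma}

\begin{proof}
The maps $f_t(x)=t^{-1}f(tx)$ are polynomial in $(x,t)$, with $f_1=f$ and
$f_0=\iota$. The embedding $(x,t)\mapsto(f_t(x),t)$ is proper. Indeed, if $t\to0$
and $f_t(x)$ stays bounded, then $f(tx)\to0$, so $tx\to0$, and then
$|f_t(x)|\ge|x|/2$.

Apply theorem \ref{Lift} to $j_s=f_{1-s}$. We get injective maps $\psi_t$ near $C$,
with $\psi_1=\id$ and $\psi_t\circ f=f_t$, which send only points of $X$ to
$f_t(\C^k)$. They are Runge maps by theorem \ref{AL}.

Choose $L$ with $\psi_0(C)$ in its interior. The maps $\eta_t(x,w)=f_t(x)+(0,w)$
tend to the identity on compact sets as $t\to0$. So for some small $t_0>0$ the map
$\eta=\eta_{t_0}$ is a Runge map near $L$, and $\psi_{t_0}(C)$ lies in the interior
of $\eta(L)$. By the properness just proved, we may also assume that
$\eta(x,w)\in f_{t_0}(\C^k)$ only for $w=0$.

Now apply theorem \ref{Lift} to $j_s(x)=f((1+cs)x)$, where $c=t_0^{-1}-1$. Use a
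compact set containing $t_0\eta(L)$ and all $t\psi_t(C)$, $t_0\le t\le1$, and let
$\phi_s$ be the flow. Define $s(t)$ by $1+cs(t)=1/t$, and put
$$
	h_t=\phi_{s(t)}\circ(t\psi_t)\quad(t_0\le t\le1),\qquad
	e=\phi_1\circ(t_0\eta).
$$
Then $h_1=\id$ and $h_t(f(x))=\phi_{s(t)}(f(tx))=f(x)$, and $h_t$ maps no other
point to $X$. Likewise $e$ is a cell on $L$, and $h_{t_0}(C)$ lies in the interior
of $e(L)$. By theorem \ref{KK} the same is true of $\Gamma(C)$ for some
$\Gamma\in\Aut(\C^n,X)$. The cell $\Gamma^{-1}\circ e$ has the required property.
\end{proof}

Put $D_s(x,w)=(x,sw)$. A cell whose image contains $f(L')$ has $L'\times\{0\}$ in
its domain, so its composition with $D_s$ is a cell on $L$ for small $s>0$. Hence
cells exist on every $L$.

\begin{lemma}
\label{unique}
If $e_1$ and $e_2$ are cells on $L$, then $e_1$ is a uniform limit on $L$ of maps
$\Gamma\circ e_2$ with $\Gamma\in\Aut(\C^n,X)$.
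\end{lemma}

\begin{proof}
By theorem \ref{KK} it is enough to join $e_1$ to $e_2$ through cells. For small
$\e>0$ the map $a=e_2^{-1}\circ e_1\circ D_\e$ is a standard cell on $L$. The
standard cells $D_s^{-1}\circ a\circ D_s$ join it, as $s\to0$, to a map
$(x,A(x)w)$ with $A(x)\in GL_m(\C)$. This map is joined to the identity through
$A(sx)$ and a path in $GL_m(\C)$.

Call the whole path $a_s$. The first $k$ components of $a_s$ stay close to $x$ if
$\e$ is small. So $e_2\circ D_\delta\circ a_s$ is defined near $L$ for small
$\delta>0$. We can now pass through cells from $e_1$ to
$e_1\circ D_\e=e_2\circ a$, then to $e_2\circ D_\delta\circ a$, then to
$e_2\circ D_\delta$, and finally to $e_2$.
\end{proof}

The rest is a relative form of Wold's argument for increasing unions of Runge
Fatou-Bieberbach domains \cite{Wo}.

\smallskip
{\em Proof of theorem \ref{Main}.}
Let $e$ be a cell on $L$ and let $C$ be a closed ball. We show that $e$ can be
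approximated on $L$ by a cell $e^+$ on an arbitrarily large $L^+$, with $C$ in the
interior of $e^+(L^+)$.

By lemma \ref{engulf} there is a cell $e'$ on some $L_1$ whose image contains
$e(L)\cup C$ in its interior. Then $(e')^{-1}\circ e$ is a standard cell on $L$. By
lemma \ref{unique} for the embedding $\iota$, it can be approximated on $L$ by some
$\Delta\in\Aut(\C^n,\C^k\times\{0\})$. Take $L^+$ so large that
$\Delta(L^+)\supset L_1$, and choose a cell $e''$ on a product of balls containing
$\Delta(L^+)$. By lemma \ref{unique} some $\Gamma\circ e''$, with
$\Gamma\in\Aut(\C^n,X)$, approximates $e'$ on $L_1$. Then
$e^+=\Gamma\circ e''\circ\Delta$ is as required.

By induction we get cells $e_\nu$ on sets $L_\nu$ which exhaust $\C^n$, such that
the closed ball of radius $\nu$ about $0$ lies in the interior of $e_\nu(L_\nu)$,
and $|e_{\nu+1}-e_\nu|<\e_\nu$ on $L_\nu$. We may choose $\e_\nu>0$ as small as we
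like once $e_\nu$ is known. If these numbers decrease fast enough, then $e_\nu$
converges to an entire map $\Psi$ which is injective on each $L_{\nu-1}$, and
$\Psi(L_\nu)$ contains the ball of radius $\nu$. So $\Psi$ is an automorphism of
$\C^n$ with $\Psi(x,0)=f(x)$, and $\Phi=\Psi^{-1}$ straightens $f$. \qed

\end{document}
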